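\documentclass[11pt]{article}

\usepackage{amsthm,amsfonts,amsmath,amssymb,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\var}{\mathbf{Var}}
\newcommand{\cov}{\mathbf{Cov}}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Ff}{F_{\mathrm{flat}}}

\title{Robust Learning of Mixtures of Log-Concave Exponential Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

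\begin{document}

\maketitle

\begin{abstract}
We show that the robust learnability of Gaussian mixtures extends to exponential families of any constant degree. Let $X$ be a mixture of a constant number of densities $e^{-p}$ on $\R^d$, where each $p$ is a sum of convex polynomials of single linear forms and of powers of nonnegative quadratics. We give a polynomial time algorithm that learns $X$ to total variation error $\poly(\eps)$, independent of $d$, when an $\eps$-fraction of the samples is adversarial. Nothing is assumed about the weights, separation or covariances of the components. The algorithm also handles all SoS-convex polynomials $p$, with an error that depends on an affine invariant smoothness parameter. If the weights are bounded below, the error can be reduced to $O(\eps^{1-\gamma})$ for any $\gamma>0$.
\end{abstract}

\section{Introduction}

\subsection{Background}

The first efficient algorithms for high dimensional robust statistics \cite{dkk,lrv} showed how to learn a Gaussian from corrupted samples. Mixtures took much longer. After the case of well separated components was settled in \cite{bk,dhkk}, Kane \cite{kane} gave an algorithm for two arbitrary Gaussians of equal weight. Liu and Moitra \cite{lm1} and Bakshi, Diakonikolas, Jia, Kane, Kothari and Vempala \cite{bdjkkv} then treated any constant number of Gaussians.

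These algorithms rest on explicit formulas. The Hermite moments of a Gaussian mixture are known polynomials in its parameters, and the algorithms estimate these moments and invert the formulas. This leaves open whether the learnability of overlapping mixtures is an accident of Gaussian algebra.

A Gaussian density is $e^{-p}$ for a convex quadratic $p$, so the natural test is to let $p$ have higher degree. Densities of this form are the maximum entropy distributions with prescribed higher moments. They appear as energy-based models in machine learning and as lattice field theories in physics. Already in degree four their moments have no useful closed form. In this paper we show that large classes of such mixtures can nevertheless be learned robustly.

\subsection{Our Results}

We use the same error model as \cite{kane}.

\begin{definition}[Strong Contamination Model]
A set of $N$ \emph{$\eps$-noisy samples} from $X$ is produced by drawing $N$ independent points from $X$ and letting an adversary, who sees all of them, change up to $\eps N$ of them arbitrarily.
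\end{definition}

\begin{definition}
A \emph{Gibbs distribution of degree $r$} is a distribution $P$ on $\R^d$ with density proportional to $e^{-p}$, where the \emph{potential} $p$ is a convex polynomial of degree at most $r$. For $\kappa\geq 2$ we say that $P$ is \emph{$\kappa$-smooth} if, in coordinates where $\cov(P)=I$, every polynomial map $u:\R^d\to\R^d$ of degree $t\ge 0$ satisfies
$$
\E_P[u^T(\nabla^2p)u]\leq \kappa^{t+1}\E_P[|u|^2].
$$
\end{definition}

Smoothness is affine invariant, so it places no restriction on how the components of a mixture relate to each other. Every nondegenerate Gaussian is $2$-smooth.

Deciding whether a quartic is convex is NP-hard \cite{aopt}. In order to output convex potentials we use the standard tractable substitute: $p$ is \emph{SoS-convex} if $u^T\nabla^2p(x)u$ is a sum of squares of polynomials in $(x,u)$. Our main theorem is the following.

\begin{theorem}\label{mainThm}
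For all $k$ and $r$ there are a constant $c>0$ and a $\poly(d/\eps)$ time algorithm with the following guarantee. Let $X=\sum_{i=1}^kw_iP_i$, where the weights are arbitrary and the $P_i$ are $\kappa$-smooth Gibbs distributions of degree $r$ with SoS-convex potentials. Given $\eps$-noisy samples from $X$, the algorithm returns a mixture $\hat X$ of $k$ Gibbs distributions of degree $r$ such that, with probability at least $2/3$,
$$
\dtv(X,\hat X)\leq \kappa\,\eps^c.
$$
\end{theorem}

Call a Gibbs distribution a \emph{product of experts} if its potential is a sum of any number of terms, each of which is a convex polynomial of one linear form or a power of a nonnegative quadratic. This class contains all nondegenerate Gaussians, the densities $\exp(-\|Ax-b\|_r^r)$ for even $r$ and injective $A$, and the convex $\phi^4$ and $O(n)$ models on arbitrary graphs. These potentials are SoS-convex, and Proposition \ref{examplesProp} shows that they always have $\kappa=O_r(1)$. For them we get a statement with no side conditions.

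\begin{corollary}\label{mainCor}
For constant $k$ and $r$, an arbitrary mixture of $k$ products of experts of degree $r$ can be learned from $\eps$-noisy samples to total variation error $\poly(\eps)$ in time $\poly(d/\eps)$.
\end{corollary}

The same proposition bounds $\kappa$ by an averaged condition number when $p$ is strongly convex, and by $\poly(d)$ for every convex $p$. The second bound means that without noise Theorem \ref{mainThm} needs no smoothness assumption at all.

Error $\Omega(\eps)$ is unavoidable in this model. We can approach this exponent when no weight is very small, if we allow a hypothesis that is not a mixture.

\begin{theorem}\label{linearThm}
For all $k,r$ and $\gamma>0$ there are a constant $C$ and a $\poly(d/\eps)$ time algorithm with the following guarantee. Let $X$ be as in Theorem \ref{mainThm}, with all $w_i\geq1/\kappa$. Given $\eps$-noisy samples from $X$, the algorithm returns an explicit, efficiently samplable density $\hat X$ such that $\dtv(X,\hat X)\leq\kappa^C\eps^{1-\gamma}$ with probability at least $2/3$.
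\end{theorem}

\subsection{Comparison with Prior Work}

For $r=2$, Corollary \ref{mainCor} is the theorem of \cite{bdjkkv} for nondegenerate Gaussians, and our argument gives a much shorter proof of it. That paper has the advantage of an explicit dependence $d^{O(k)}$ on the dimension, which matches the statistical query lower bound of \cite{dks}. We do not optimize the exponent. Liu and Moitra \cite{lm2} obtain error $\tilde O(\eps)$ for Gaussian mixtures whose weights are bounded below and whose variances are bounded above and below. Theorem \ref{linearThm} has a slightly larger error, but allows any degree and arbitrary covariances.

Much less was known for other components. The robust clustering algorithm of \cite{bk} applies to certain non-Gaussian distributions, but needs the components to be separated. The noiseless theory of \cite{bs} needs the moments to be polynomials in the parameters. A single density $e^{-p}$ can be learned from clean samples by score matching \cite{hyv,prslmr,sjmvl}, and robust parameter estimation in a single exponential family is studied in \cite{psbr}. See also \cite{ss} for recent work on mixtures of exponential families. To our knowledge, no polynomial time algorithm with dimension independent error was known for overlapping components of degree $r>2$, even when $k=2$.

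\subsection{Techniques}

Our substitute for moment formulas is a differential equation. Along any line, a mixture of $k$ densities $e^{-p_i}$ satisfies a linear differential equation of order $k$ with polynomial coefficients. After integration by parts, this equation becomes a linear relation among moments, so it can be found by linear algebra.

We first need the moments. We filter the data until it satisfies a Poincar\'e inequality for low degree polynomials in its own isotropic position. Each component satisfies such an inequality. Hence a violating polynomial either detects outliers, which we remove, or separates the components, in which case we split the sample and start again. Once there is no violation, the empirical moments are accurate and all components induce comparable Sobolev norms on polynomials.

We then compute an operator $\cL$ of minimal order that nearly annihilates the data. Some component may be almost supported on a hyperplane. A solution of a linear differential equation can be singular only where the leading coefficient vanishes, and a quantitative form of this fact shows that the leading coefficient of $\cL$ is small on one such component. Differentiating that coefficient at a sample point reveals a hyperplane, and we split the sample again.

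If there is no such component, we look for all differential operators $E$ with $\cL EX\approx0$. Minimality of $\cL$ forces $EX$ to be nearly a linear combination of the components, and every component arises in this way. This confines the moments of the components to a known space of dimension at most $k$. We search that space and recover each potential from its moments by score matching.

Several ingredients have precedents. The filter follows \cite{dkk,kane}, and Poincar\'e inequalities were used for robust estimation in \cite{ks}. The scheme of repeated partial clustering, with separate treatment of flat components, is from \cite{bdjkkv}. Annihilating operators were used for univariate moment inversion in \cite{bat}, and for generating functions of Gaussian mixtures in \cite{lm1,lm2}. Our search for $E$ adapts the eigenring method for factoring differential operators \cite{singer}. Finding a subspace from the gradient of a vanishing polynomial is the idea of \cite{vms}. The hypotheses in Theorem \ref{linearThm}, which are polynomials times rough estimates of the components, follow \cite{lm2}.

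\subsection{Structure of the Paper}

Section \ref{backSec} collects analytic facts and sets up our conventions for error terms. Section \ref{sepSec} explains how to split the sample, and Section \ref{momSec} analyzes the filter. Section \ref{odeSec} finds the differential equation, and Section \ref{recSec} uses it to find the components. We prove Theorem \ref{mainThm} in Section \ref{allSec} and Theorem \ref{linearThm} in Section \ref{linSec}. Section \ref{concSec} lists open problems.

\section{Background}\label{backSec}

\subsection{Notation}

Implied constants may depend on $k$, $r$ and the degrees of the polynomials involved, but never on $d$. Polynomials may take values in any Euclidean space, and $|\cdot|$ is the Euclidean or Frobenius norm. We identify a measure with its density. For a measure $\nu$ we write $\nu(f)=\int f\,d\nu$ and $\|f\|_\nu^2=\nu(|f|^2)$, and $|\nu|_{L^1}$ is its total absolute mass. The component $P_i$ has potential $p_i$, mean $\mu_i$ and covariance $\Sigma_i$. We abbreviate $\|f\|_{P_i}$ and $\var_{P_i}(f)$ to $\|f\|_i$ and $\var_i(f)$.

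We count real arithmetic operations, and ignore rounding in eigenvalue computations and semidefinite programs.

\subsection{Polynomials of Log-Concave Variables}

We rely on two dimension-free results.

\begin{fact}[Carbery and Wright \cite{cw}]\label{cwFact}
Let $\nu$ be a log-concave distribution and $f$ a polynomial of degree at most $t$ with $\|f\|_\nu>0$. Then for $\alpha>0$, $q\geq2$ and a universal constant $C$,
$$
\nu\big(|f|\leq\alpha\|f\|_\nu\big)\leq Ct\alpha^{1/t},\qquad \nu(|f|^q)^{1/q}\leq(Cq)^t\|f\|_\nu .
$$
In particular, $\big\||f|\,|g|\big\|_\nu=\Theta(\|f\|_\nu\|g\|_\nu)$ for polynomials $f,g$ of bounded degree.
\end{fact}

\begin{fact}[Bizeul, Klartag and Lehec \cite{bkl}]\label{klsFact}
There is a universal constant $C$ such that $\var_\nu(f)\leq C\,\nu(\nabla f^T\Sigma\nabla f)$ for every log-concave distribution $\nu$ with covariance $\Sigma$ and every smooth $f\in L^2(\nu)$.
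\end{fact}

Fact \ref{klsFact} is the recently resolved Kannan--Lov\'asz--Simonovits conjecture. It was also proved by Song and Zhang, and in \cite{bkas}. For Gaussians it is classical.

We identify a symmetric $j$-tensor $A$ with the form $\langle A,\xi^{\otimes j}\rangle$ in a variable $\xi\in\R^d$. This gives a norm on polynomials in $\xi$, with different degrees orthogonal. In bounded degree it is within constant factors of the $L^2$ norm for a standard complex Gaussian $\xi$. Hence $|ab|=\Theta(|a||b|)$ by Fact \ref{cwFact}. We regard a polynomial $a(x,\xi)$ as a polynomial in $x$ with values in this Euclidean space. A second application of Fact \ref{cwFact} gives
\begin{equation}\label{multEq}
\|ab\|_\nu=\Theta(\|a\|_\nu\|b\|_\nu)
\end{equation}
for log-concave $\nu$ and polynomials $a,b$ of bounded degree in $(x,\xi)$.

\subsection{Distance Between Gibbs Distributions}

The next lemma uses the self-concordance argument of \cite{be}.

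\begin{lemma}\label{tvLem}
Let $P,P'$ be Gibbs distributions of degree $r$ with potentials $p,p'$, and let $\sigma^2=\var_P(p'-p)$. If either $\sigma$ or $\dtv(P,P')$ is less than a sufficiently small constant, then $\dtv(P,P')=\Theta(\sigma)$. In that case, for every $D$ there is a polynomial $R$ of degree at most $rD$ with
$$
\|R-1\|_P=O_D(\sigma),\qquad |P'-RP|_{L^1}=O_D(\sigma^D).
$$
\end{lemma}
\begin{proof}
Suppose that $\sigma$ is small. Let $q=p'-p$, and for $\theta\in[0,1]$ let $P_\theta$ be the Gibbs distribution with potential $p+\theta q$. Up to sign, the derivative of $V(\theta)=\var_{P_\theta}(q)$ is the third central moment of $q$, which is $O(V^{3/2})$ by Fact \ref{cwFact}. Hence $V\leq4\sigma^2$ on $[0,1]$.

We have $\partial_\theta P_\theta=-(q-P_\theta(q))P_\theta$. By induction, $\partial_\theta^jP_\theta=R_{j,\theta}P_\theta$, where $R_{j,\theta}$ is a fixed polynomial in $q-P_\theta(q)$ and the central moments of $q$, homogeneous of degree $j$ in $q$. Thus $\|R_{j,\theta}\|_{P_\theta}=O_j(\sigma^j)$. Taylor's theorem in $L^1$ gives both $\dtv(P,P')=O(\sigma)$ and the polynomial $R$.

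Now suppose that $\tau=\dtv(P,P')$ is small. By Markov's inequality, $|P'/P-1|\leq4\tau$ with $P$-probability at least $1/2$. On this event the polynomial $\log(P'/P)$ is $O(\tau)$, so $\sigma=O(\tau)$ by Fact \ref{cwFact}.
\end{proof}

\subsection{Smoothness}

For a vector field $u$ let $\delta u=\nabla p\cdot u-\mathrm{div}\,u$. Integration by parts gives
\begin{equation}\label{steinEq}
P(f\,\delta u)=P(\nabla f\cdot u),\qquad \|\delta u\|_P^2=P\big(\tr((\nabla u)^2)\big)+P\big(u^T(\nabla^2p)u\big).
\end{equation}

\begin{lemma}\label{bernsteinLem}
Let $P$ be $\kappa$-smooth with covariance $\Sigma$. For polynomials $f$ and $u$ of degree at most $t$,
$$
\|\Sigma^{1/2}\nabla f\|_P\leq t\kappa^{t/2}\|f\|_P,\qquad \|\delta u\|_P\leq(t+1)\kappa^{(t+1)/2}\|\Sigma^{-1/2}u\|_P.
$$
\end{lemma}
\begin{proof}
We may assume that $\Sigma=I$. The first bound is trivial for $t=0$. By \eqref{steinEq}, $\|\delta u\|_P\leq\|\nabla u\|_P+\kappa^{(t+1)/2}\|u\|_P$, so the first bound in degree $t$ implies the second in degree $t$. Also $\|\nabla f\|_P^2=P(f\,\delta\nabla f)$, so the second bound in degree $t$ implies the first in degree $t+1$.
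\end{proof}

\begin{proposition}\label{examplesProp}
Let $P$ be a Gibbs distribution of degree $r$.
\begin{enumerate}[label=(\alph*)]
\item If $P$ is a product of experts, then it is $O_r(1)$-smooth and its potential is SoS-convex.
\item If in some coordinates $\nabla^2p\succeq I$ and $\E_P\|\nabla^2p\|_{\mathrm{op}}^2\leq L^2$, then $P$ is $O(L)$-smooth.
\item In all cases $P$ is $\poly(d)$-smooth.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Put $P$ in isotropic position. The Hessian of $\phi(v\cdot x)$ is $\phi''(v\cdot x)vv^T$. For a nonnegative quadratic $q$, the Hessian of $q^m$ is $mq^{m-1}\nabla^2q+m(m-1)q^{m-2}\nabla q\nabla q^T$. Both $\phi''$ and $q$ are sums of squares, so $p$ is SoS-convex. Since $\nabla q\nabla q^T\preceq2q\nabla^2q$, we also get
$$
K\preceq\nabla^2p\preceq rK,\qquad K(x)=\sum_ah_a(x)M_a,
$$
where the $h_a$ are nonnegative polynomials of degree at most $r$ and the $M_a$ are constant positive semidefinite matrices. Write $\bar h_a=P(h_a)$ and $|u|_a^2=u^TM_au$. Let $\lambda$ be the top eigenvalue of $\bar K=P(K)$, with unit eigenvector $e$. For $u$ of degree $t$, Fact \ref{cwFact} gives
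$$
P(u^T(\nabla^2p)u)\leq r\sum_a\|h_a\|_P\,P(|u|_a^4)^{1/2}\leq O_r(1)^{t+1}\sum_a\bar h_aP(|u|_a^2)\leq O_r(1)^{t+1}\lambda\|u\|_P^2 .
$$
It remains to bound $\lambda$.

The functions $\delta\nabla\psi$, for smooth compactly supported $\psi$, are dense in the mean zero subspace of $L^2(P)$ (see \cite{cfm}). Choose a sequence of fields $u=\nabla\psi$ with $\delta u\to e\cdot x$. By \eqref{steinEq},
$$
P(u)=P(x\,\delta u)\to e,\qquad P(u^TKu)\leq\|\delta u\|_P^2\to1.
$$
Also $\|u\|_P^2=P(\psi\,\delta u)$, so $\|u\|_P=O(1)$ by Fact \ref{klsFact}. The event $h_a<\alpha\bar h_a$ has probability $O_r(\alpha^{1/r})$. Splitting $P(u)$ according to this event and using Cauchy--Schwarz,
$$
\bar h_a|P(u)|_a^2\leq\frac2\alpha P(h_a|u|_a^2)+O_r(\alpha^{1/r})\,\bar h_aP(|u|_a^2).
$$
Summing over $a$ and passing to the limit gives $\lambda\leq2/\alpha+O_r(\alpha^{1/r})\lambda$. Taking $\alpha$ to be a small constant shows that $\lambda=O_r(1)$.

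(b) The Brascamp--Lieb inequality gives $\Sigma\preceq I$. Therefore
$$
P(u^T(\nabla^2p)u)\leq L\,P(|u|^4)^{1/2}\leq O(1)^tL\,P(u^T\Sigma^{-1}u).
$$

(c) An isotropic log-concave density varies by a factor of at most $2^{O(d)}$ on the ball of radius $1/9$ about the origin \cite{lv2}. So the nonconstant coefficients of $p$ are $\poly(d)$, and hence so is $\E_P\|\nabla^2p\|_{\mathrm{op}}^2$. Now apply Cauchy--Schwarz as in (b).
\end{proof}

\subsection{Samples and Tournaments}\label{sampleSec}

We fix constants $t_1<t_2<T$, each sufficiently large in terms of $k$, $r$ and its predecessors. Among the $N$ samples before corruption, suppose that $N_i$ come from $P_i$, and let $\nu_i$ be their empirical distribution. We call the sample \emph{good} if $|N_i/N-w_i|\leq\eps/2$ for all $i$, and the following hold whenever $w_i\geq\eps$:
\begin{enumerate}[label=(G\arabic*)]
\item $|\nu_i(f)-P_i(f)|\leq\eps\|f\|_i$ for all real polynomials $f$ of degree at most $2T$.
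\item $|\nu_i(f\in I)-P_i(f\in I)|\leq\eps$ for all such $f$ and all intervals $I$.
\end{enumerate}
For a suitable $N=\poly(d/\eps)$ the sample is good with probability $0.99$. For (G1) apply Chebyshev's inequality to an orthonormal basis, and for (G2) use the VC inequality. When $\eps$ is small, (G1) and Fact \ref{cwFact} give $\|f\|^2_{\nu_i}\leq2\|f\|^2_i$ in degree at most $T$.

We will select a final answer with the usual tournament (see \cite[Section 2.6]{kane}). Suppose that we have polynomially many hypotheses which we can sample and evaluate, and that one is within $\eta\geq\eps$ of $X$. The tournament finds one within $O(\eta)$ of $X$. It only requires that the uncorrupted sample estimate, to within $\eps$, the probability of each set on which one hypothesis exceeds another. Our hypotheses depend on the sample, but they have $\poly(d)$ real parameters and are evaluated by $\poly(d)$ arithmetic operations, comparisons and exponentiations. Sets defined in this way have VC dimension $\poly(d)$ \cite{km}, so the requirement holds for all of them at once.

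\subsection{Negligible Quantities}\label{neglSec}

Most of the paper is devoted to the following statement.

\begin{proposition}\label{listProp}
There are a constant $c_0>0$ and a polynomial time algorithm that turns the noisy samples into a list of efficiently samplable Gibbs distributions of degree $r$, with the following property. If the sample is good and $\kappa\leq\eps^{-c_0}$, then each $P_i$ with $w_i\geq\eps^{c_0}$ is within total variation distance $\eps^{c_0}$ of a member of the list.
\end{proposition}

We describe the algorithm as making a bounded number of guesses, each from polynomially many options. The list consists of the outputs for all possible guesses. The algorithm does not depend on $c_0$, which lets us avoid tracking exponents.

Suppose that the proposition fails with $c_0=1/n$ for every $n$, and choose a counterexample for each $n$. From now on every object, including $d$ and $\eps$, depends on $n$. Since $\kappa\geq2$, we have $\eps\leq2^{-n}$. Fix a nonprincipal ultrafilter on the values of $n$, and interpret each assertion as holding on a set in the ultrafilter. In particular, a choice among boundedly many alternatives may be treated as independent of $n$.

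A quantity $A\geq0$ is \emph{negligible} if $A\leq\eps^c$ for some constant $c>0$. It is \emph{moderate} if $A\leq\eps^{-c}$ for every constant $c>0$. Products of moderate quantities are moderate, and a negligible quantity times a moderate one is negligible. Every $A$ is either negligible or has a moderate reciprocal. We write $A\lesssim B$ if $A$ is at most a moderate multiple of $B$, and $A\ll B$ if it is at most a negligible multiple. We write $A\approx B$ if $A\lesssim B\lesssim A$. A relation that holds for every sequence of polynomials holds uniformly, since we may take the worst polynomial for each $n$.

In our counterexample $\kappa$ is moderate, and some component of non-negligible weight is at non-negligible distance from every output. We will show that this is impossible.

\section{Separated Components}\label{sepSec}

The algorithm maintains a subset $Y$ of the noisy samples. Let $J$ be a nonempty set of components of non-negligible weight. The \emph{inliers} of $Y$ are its uncorrupted samples from components in $J$, and its other points are \emph{outliers}. We say that $Y$ \emph{represents} $J$ if it has $\ll N$ outliers and omits $\ll N$ of the original samples from $J$. Initially $Y$ is the whole input, which represents the set of all components of non-negligible weight. We write
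$$
\omega_i=\frac{N_i}{\sum_{j\in J}N_j},\qquad F=\sum_{i\in J}\omega_iP_i,\qquad \hat F=\sum_{i\in J}\omega_i\nu_i .
$$

A real polynomial $f$ of degree at most $T$ is \emph{splitting} if it is nonconstant and $\var_i(f)\ll\var_F(f)$ for some $i\in J$.

\begin{lemma}\label{splitLem}
If $f$ is splitting, there are an interval $I$ and a partition of $J$ into nonempty sets $J',J''$ such that $P_j(f\notin I)$ is negligible for $j\in J'$ and $P_j(f\in I)$ is negligible for $j\in J''$. If $Y$ represents $J$, then $\{y\in Y:f(y)\in I\}$ represents $J'$ and the rest of $Y$ represents $J''$.
\end{lemma}
\begin{proof}
Normalize so that $P_i(f)=0$ and $\var_F(f)=1$. Let $J'$ consist of the $j$ for which $\|f\|_j$ is negligible. It contains $i$, and it is not all of $J$ because $\|f\|_F\geq1$. Choose $c>0$ with $\|f\|_j\leq\eps^{2c}$ for $j\in J'$, and let $I=[-\eps^c,\eps^c]$. The claim for $J'$ is Chebyshev's inequality, and the claim for $J''$ is Fact \ref{cwFact}. The statement about $Y$ follows from (G2).
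\end{proof}

To \emph{split along $f$}, the algorithm guesses one of the $O(N^2)$ ways in which an interval can divide the values of $f$ on $Y$. It then guesses one of the two parts and restarts with that part as $Y$.

\section{Moment Estimation}\label{momSec}

Suppose that $Y$ represents $J$. We give each point of $Y$ weight $1$ and repeat the following round.
\begin{enumerate}
\item Let $Q$ be the distribution on $Y$ proportional to the weights. Stop if some nonzero polynomial of degree at most $T$ vanishes at all points of positive weight. Otherwise change coordinates so that $Q$ has mean $0$ and covariance $I$.
\item Among nonzero real polynomials of degree at most $T$ with $Q(f)=0$, find one that maximizes $\rho=\|f\|_Q^2/\|\nabla f\|_Q^2$. This is an eigenvalue problem.
\item Multiply the weight of each $y$ by $1-f(y)^2/M$, where $M$ is the maximum of $f^2$ on the support of $Q$.
\end{enumerate}
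Each round shrinks the support, so there are at most $N$ rounds. The algorithm guesses one of them and works with its $Q$, in its coordinates. It can then compute the Sobolev norm
$$
\|g\|_*^2=\sum_{j\geq0}\|\nabla^jg\|_Q^2 .
$$

\begin{proposition}\label{filterProp}
There is a round in which either $f$ is splitting, or the following hold for all $i\in J$ and all real polynomials $g$ of degree at most $T$:
\begin{gather}
\|\Sigma_i\|_{\mathrm{op}}\lesssim1,\qquad \cov(F)\succeq I/2,\label{covEq}\\
\|g\|_*\approx\sum_{j\geq0}\|\nabla^jg\|_i,\label{sobEq}\\
|Q(g)-F(g)|\ll\|g\|_* .\label{momEq}
\end{gather}
\end{proposition}
\begin{proof}
Call a round \emph{safe} if the outliers contribute at least half of $Q(f^2)$. In a safe round the inliers lose no more weight than the outliers. So as long as all previous rounds were safe, we have $|Q-\hat F|_{L^1}\leq\eta$, and the outliers have $Q$-mass at most $\eta$, for a negligible $\eta$ that does not depend on the round.

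Consider any such round. By Fact \ref{cwFact} and (G2), there is a constant $\alpha>0$ such that the event $|g|\geq\alpha\|g\|_i$ has $\nu_i$-probability at least $1/2$. Its $Q$-probability is therefore at least $\omega_i/4$, and so
\begin{equation}\label{domEq}
\|g\|_i\lesssim\|g\|_Q .
\end{equation}
In particular the filter does not stop in this round. It follows that there is a first unsafe round, and this is the one we choose.

Applying \eqref{domEq} to linear functions shows that $\|\Sigma_i\|_{\mathrm{op}}\lesssim1$. Fact \ref{klsFact} then gives
\begin{equation}\label{poinEq}
\var_i(g)\lesssim\|\nabla g\|_i^2\lesssim\|\nabla g\|_Q^2 .
\end{equation}

Let $Q'$ be the restriction of $Q$ to the inliers. Then $Q'(f^2)\geq\|f\|_Q^2/2$. Since $Q(f)=0$, Cauchy--Schwarz on the outliers gives $|Q'(f)|\leq\sqrt\eta\|f\|_Q$. Hence $Q'((f-a)^2)\geq\|f\|_Q^2/3$ for every $a\in\R$. As $Q'\leq2\hat F$, condition (G1) implies that $\var_F(f)=\Omega(\|f\|_Q^2)$. If $\rho$ is not moderate, then \eqref{poinEq} gives $\var_i(f)\lesssim\|f\|_Q^2/\rho\ll\var_F(f)$, so $f$ is splitting.

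Suppose instead that $\rho$ is moderate, so that $\|g-Q(g)\|_Q\lesssim\|\nabla g\|_Q$ for all $g$. Applying \eqref{domEq} to $g-Q(g)$ gives $|P_i(g)-Q(g)|\lesssim\|\nabla g\|_Q$. Therefore
$$
\|g\|_Q\lesssim\|g\|_i+\|\nabla g\|_Q .
$$
This inequality and \eqref{domEq} extend to tensor valued $g$ by summing squares over the entries. Applying them to $g,\nabla g,\nabla^2g,\ldots$ proves \eqref{sobEq}. Next,
$$
|Q(g)-\hat F(g)|\leq\sqrt\eta\,\big(Q(g^2)+\hat F(g^2)\big)^{1/2}\ll\|g\|_Q
$$
by (G1) and \eqref{domEq}. Another use of (G1) gives \eqref{momEq}. Finally, for a unit vector $v$, both $v\cdot x$ and $(v\cdot x)^2$ have moderate norm $\|\cdot\|_*$, by \eqref{sobEq} and Fact \ref{cwFact}. So \eqref{momEq} shows that $\var_F(v\cdot x)$ is negligibly far from $1$.
\end{proof}

In the next two sections we assume that the second alternative holds. Note that \eqref{sobEq}, the Leibniz rule and Fact \ref{cwFact} give
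\begin{equation}\label{prodEq}
\|ab\|_*\lesssim\|a\|_*\|b\|_* .
\end{equation}
Here $ab$ may be a tensor product, a product of polynomials in $(x,\xi)$, or a contraction of indices of $a$ with indices of $b$. We call a polynomial moderate or negligible according to its norm $\|\cdot\|_*$.

\section{A Differential Equation for the Mixture}\label{odeSec}

Call $i\in J$ \emph{flat} if the least eigenvalue of $\Sigma_i$ is negligible, and \emph{round} otherwise. Write $\delta_iu=\nabla p_i\cdot u-\mathrm{div}\,u$. For round $i$, Lemma \ref{bernsteinLem} and \eqref{sobEq} give
\begin{equation}\label{roundEq}
\|g\|_*\approx\|g\|_i\approx\|g\|_Q,\qquad\|\delta_iu\|_*\lesssim\|u\|_* .
\end{equation}
Taking $u$ to be a coordinate vector shows that each partial derivative of $p_i$ of positive order is moderate. Expand such a derivative at $0$ in a Taylor series about $x$, and average over $x\sim P_i$. This shows that the nonconstant coefficients of $p_i$ are at most $d^r/\eps$. We call a polynomial of degree at most $r$ \emph{admissible} if it has this property and its constant term is zero.

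\subsection{Differential Operators}

The divergence can increase norms by a factor of $\sqrt d$, so we must center our derivatives. The algorithm solves a semidefinite program to find an admissible $p_0$ that minimizes the operator norm of
$$
\delta_0u=\nabla p_0\cdot u-\mathrm{div}\,u
$$
on fields of degree at most $T-r$, with $\|\cdot\|_*$ on both sides. If there is no round component, $p_0$ will play no role. Until Section \ref{findSec} we assume that there is one.

By \eqref{roundEq}, $\delta_0$ has moderate norm. Moreover, $u=\nabla(p_0-p_i)$ is moderate for every round $i$, because
$$
\|u\|_*^2\lesssim Q(|u|^2)\leq\big\||u|^2\big\|_*=\|(\delta_0-\delta_i)u\|_*\lesssim\|u\|_* .
$$

Let $\nabla_0=\nabla+\nabla p_0$. Its $d$ components commute, and its adjoint with respect to Lebesgue measure is $\delta_0$. Let $\cD=\xi\cdot\nabla$ and $\cD_0=\xi\cdot\nabla_0$, with derivatives taken in $x$. We use two kinds of operators:
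$$
\cL=\sum_ja_j(x,\xi)\,\cD_0^j,\qquad E=\sum_j\langle c_j(x),\nabla_0^j\rangle .
$$
In a \emph{line operator} $\cL$ the $a_j$ are polynomials in $(x,\xi)$. In a \emph{scalar operator} $E$ the polynomial $c_j$ takes values in symmetric $j$-tensors. We set $\|\cL\|^2=\sum\|a_j\|_*^2$ and $\|E\|^2=\sum\|c_j\|_*^2$. A composition of moderate scalar operators is again a moderate scalar operator. Indeed, by the Leibniz rule its coefficients are sums of contractions of coefficients of one factor with derivatives of coefficients of the other, so \eqref{prodEq} applies.

Operators act on measures in the weak sense. For a possibly tensor valued measure $G$, or a derivative of one, let
$$
[G]_t=\sup\Big\{\int\langle g,G\rangle:\ \deg g\leq t,\ \|g\|_*\leq1\Big\}.
$$
This is a Euclidean norm on the moments of $G$ of degree at most $t$. We have $[P_i]_T\lesssim1$ and $[Q-F]_T\ll1$. By \eqref{prodEq} and the bound on $\delta_0$, an operator $A$ of either kind satisfies
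\begin{equation}\label{opEq}
[AG]_{t-O(1)}\lesssim\|A\|\,[G]_t .
\end{equation}

We write $G\equiv G'$ if $[G-G']_t$ is negligible, with the following convention for $t$. Relations that come from \eqref{momEq}, or from the smallness of a polynomial or of a total variation distance, start with $t=T$. Relations that come from a search by the algorithm start with $t=t_2$. We will apply boundedly many moderate operators, each of which lowers $t$ by an amount depending only on $k,r,t_1$. So relations of the first kind remain valid in degree $t_2$, and those of the second kind remain valid in any degree that is bounded in terms of $k,r,t_1$. This is all that we will use.

Call round components $i,j$ \emph{equivalent} if $\nabla(p_i-p_j)$ is negligible. In that case $\dtv(P_i,P_j)$ is negligible by \eqref{poinEq} and Lemma \ref{tvLem}, so $P_i\equiv P_j$ by Cauchy--Schwarz. Number the components so that $1,\ldots,s$ represent the equivalence classes. Then
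\begin{equation}\label{decompEq}
Q\equiv F\equiv\sum_{i=1}^s\omega_i'P_i+\Ff,
\end{equation}
where the $\omega_i'$ are non-negligible and $\Ff=\sum_{j\text{ flat}}\omega_jP_j$.

Let $\beta_i=\cD(p_0-p_i)$. For any polynomial $R$ we have $\cD_0(RP_i)=((\cD+\beta_i)R)P_i$. Hence
$$
\cL(RP_i)=(\cL_iR)P_i,\qquad\text{where }\ \cL_iR=\sum_ja_j(\cD+\beta_i)^jR .
$$

\subsection{Reduction to One Variable}

Let $\cR$ be the ring of moderate polynomials in $(x,\xi)$ of bounded degree, modulo the negligible ones. In this definition we use the $L^2$ norm of one round component, which is equivalent to $\|\cdot\|_*$ in the degrees we need. By \eqref{multEq}, $\cR$ is an integral domain. By Lemma \ref{bernsteinLem}, $\cD$ acts on it as a derivation, and each element is killed by a power of $\cD$. The elements $\beta_1,\ldots,\beta_s$ of $\cR$ are distinct.

\begin{lemma}\label{algLem}
The following hold in $\cR$.
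\begin{enumerate}[label=(\alph*)]
\item If $R\neq0$ and $i\neq l$, then $(\cD+\beta_i-\beta_l)R\neq0$.
\item There is a nonzero line operator $\cL$ of order at most $s$, with coefficients of degree $O_{k,r}(1)$, such that $\cL_i1=0$ for all $i\leq s$.
\item Let $\cL$ be any nonzero line operator of order at most $s$ with $\cL_i1=0$ for all $i\leq s$. If $\cL_lR=0$ for some $l\leq s$, then $\cD R=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (b) asks for a nonzero solution of $s$ homogeneous linear equations in $s+1$ unknowns over a domain. Cramer's rule gives one whose entries are minors of the matrix $((\cD+\beta_i)^j1)_{i,j}$, up to sign, or zero.

For the other parts, the elements involved and all their derivatives generate a finitely generated domain over $\mathbb Q$. It has an embedding $\iota$ into $\C$. The map $a\mapsto\sum_j\iota(\cD^ja)z^j/j!$ is then an injective ring homomorphism into $\C[z]$ that turns $\cD$ into $d/dz$. So we may work in $\C[z]$, where (a) follows by comparing degrees.

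For (c), let $y_i=\exp(\int\beta_i\,dz)$. The exponents differ by nonconstant polynomials, so the $y_i$ are linearly independent over $\C[z]$. They solve the nonzero equation $\sum_ja_jy^{(j)}=0$ of order at most $s$, and hence span its solutions over $\C$. Since $Ry_l$ is also a solution, $R$ is constant in $z$.
\end{proof}

Part (a) allows us to isolate one component with a differential operator.

\begin{lemma}\label{isoLem}
Let $R_1,\ldots,R_s$ be moderate polynomials of degree at most $t$. There is a bound $t'$, depending only on $k,r,t$, for which the following hold.
\begin{enumerate}[label=(\alph*)]
\item Suppose that the $R_i$ are real valued and $R_1$ is not negligible. Then there is a moderate scalar operator $E$, of order and degree at most $t'$, such that $E(\sum_iR_iP_i)=RP_1$ with $R-1$ negligible.
\item Suppose that the $R_i$ take values in a common Euclidean space and $[\sum_iR_iP_i]_{t'}$ is negligible. Then every $R_i$ is negligible.
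\end{enumerate}
\end{lemma}
\begin{proof}
(a) Fix $l\neq1$ and $m>\deg R_l$. The operator $(\nabla+\nabla p_l)^m$ sends $R_iP_i$ to $P_i$ times the symmetric tensor $(\cD+\beta_i-\beta_l)^mR_i$. This tensor is zero for $i=l$. For $i=1$ it is a non-negligible polynomial $b$, by Lemma \ref{algLem}(a). The scalar operator $\langle b,(\nabla+\nabla p_l)^m\rangle$ is moderate, since $\nabla(p_l-p_0)$ is. It removes the $l$th term and replaces $R_1$ by $|b|^2$, which is not negligible. It replaces the other $R_i$ by moderate polynomials, and terms that were zero remain zero.

Repeating this for each $l\neq1$ leaves a single term $R_1P_1$. Let $m$ be the largest integer for which $\nabla^mR_1$ is not negligible. By \eqref{poinEq}, $\nabla^mR_1$ differs negligibly from its mean $b=P_1(\nabla^mR_1)$, so $|b|$ is not negligible. Applying $|b|^{-2}\langle b,(\nabla+\nabla p_1)^m\rangle$ finishes the construction.

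(b) Suppose that $R_1$, say, is not negligible. Taking inner products with $R_1$ gives a relation $\sum_i\langle R_1,R_i\rangle P_i\equiv0$ whose first coefficient is not negligible. If $t'$ is large enough, part (a) and \eqref{opEq} show that $[P_1]_0$ is negligible. But $[P_1]_0=1$.
\end{proof}

\subsection{Finding the Equation}\label{findSec}

The algorithm guesses $s\in\{0,\ldots,k\}$, where $s=0$ means that no component is round. Among line operators of order at most $s$ with coefficients of degree at most $t_1$, it finds one that minimizes $[\cL Q]_{t_2}$ subject to $\|\cL\|=1$. This is a singular value computation.

To analyze it we need an identity for the flat part. Say that a moderate polynomial $g(x,\xi)$ \emph{vanishes on the flat components} if $\|g\|_j$ is negligible for every flat $j$. Then $g\Ff\equiv0$ by Cauchy--Schwarz. Moving $g^m$ past the derivatives gives
$$
g^m\cD_0^j\Ff=\sum_{l=0}^j(-1)^l\binom jl\cD_0^{j-l}\big((\cD^lg^m)\Ff\big).
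$$
For $l<m$ the polynomial $\cD^lg^m$ is a moderate multiple of $g$, and so is $\cD^mg^m-m!(\cD g)^m$. Therefore
\begin{equation}\label{flatEq}
g^m\cD_0^j\Ff\equiv0\quad(j<m),\qquad g^m\cD_0^m\Ff\equiv(-1)^mm!\,(\cD g)^m\Ff .
\end{equation}

For each flat $j$ choose a unit vector $v_j$ with $v_j^T\Sigma_jv_j$ negligible, and let
$$
h(x)=\prod_{j\text{ flat}}v_j\cdot(x-\mu_j).
$$
This polynomial is moderate, and it vanishes on the flat components by \eqref{multEq}. Its top derivative $\cD^{\deg h}h=(\deg h)!\prod_j(v_j\cdot\xi)$ does not depend on $x$ and has norm $\Theta(1)$. In particular $h$ is not negligible.

\begin{lemma}\label{eqLem}
The operator found by the algorithm satisfies $\cL\Ff\equiv0$, and $\cL_i1$ is negligible for all $i\leq s$.
\end{lemma}
\begin{proof}
If $s=0$, then $hQ\equiv0$, so the minimum is negligible and $\cL\Ff\equiv\cL Q\equiv0$.

Otherwise let $\cL'$ be given by Lemma \ref{algLem}(b). The operator $h^{s+1}\cL'$ has non-negligible norm, because $\cR$ is a domain. By \eqref{decompEq} and \eqref{flatEq}, $h^{s+1}\cL'Q\equiv0$. Again the minimum is negligible, so $\cL Q\equiv0$. Multiplying by $h^{s+1}$ removes the flat part and leaves
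$$
\sum_{i=1}^s\omega_i'h^{s+1}(\cL_i1)P_i\equiv0 .
$$
By Lemma \ref{isoLem}(b), each $h^{s+1}\cL_i1$ is negligible, and hence so is each $\cL_i1$. Now \eqref{decompEq} gives $\cL\Ff\equiv\cL Q\equiv0$.
\end{proof}

\section{Recovering the Components}\label{recSec}

Let $\cL=\sum_ja_j\cD_0^j$ be the operator just found. We use it in different ways according to whether there is a flat component.

\begin{proposition}\label{flatProp}
If some component is flat, then from $\cL$ and $Y$ we can compute polynomially many linear functions, one of which is splitting.
\end{proposition}
\begin{proof}
Let $m$ be the largest index for which $a_m$ is not negligible. We first show that $\|a_m\|_j$ is negligible for some flat $j$.

The sequence $h,\cD h,\ldots,\cD^{\deg h}h$ begins with a polynomial that vanishes on the flat components and ends with one that does not. So it contains a $g$ that vanishes on the flat components, such that $\|\cD g\|_j$ is not negligible for some flat $j$. Let $b=(\cD g)^ma_m$. By Lemma \ref{eqLem} and \eqref{flatEq},
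$$
0\equiv g^m\cL\Ff\equiv(-1)^mm!\,b\,\Ff .
$$
Test this relation against $b$. Since $\Ff$ is a positive measure, $\|b\|_j$ is negligible. By \eqref{multEq}, so is $\|a_m\|_j$.

On the other hand, $\|a_m\|_*$ is not negligible. By \eqref{sobEq}, there is an $l$ such that $\|\nabla^la_m\|_j$ is negligible and $\|\nabla^{l+1}a_m\|_j$ is not. By averaging, some nonconstant real entry $f$ of $\nabla^la_m$ satisfies $\|f\|_j\ll\|\nabla f\|_j$. Lemma \ref{bernsteinLem} now gives
$$
P_j(\nabla f^T\Sigma_j\nabla f)\lesssim\|f\|_j^2\ll P_j(|\nabla f|^2).
$$
Sum the two integrands over the inliers of $Y$ that came from $P_j$. By (G1), the first sum is at most $2N_jP_j(\nabla f^T\Sigma_j\nabla f)$. By (G2) and Fact \ref{cwFact}, applied to each partial derivative of $f$, the second is $\Omega(N_jP_j(|\nabla f|^2))$. So there is a $y\in Y$ for which $v=\nabla f(y)$ is nonzero and $v^T\Sigma_jv\ll|v|^2$. By \eqref{covEq}, the function $v\cdot x$ is splitting. There are polynomially many choices of $m$, $l$, $f$ and $y$.
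\end{proof}

\begin{proposition}\label{spanProp}
If no component is flat, then we can compute a space $U$ of linear functionals on polynomials of degree at most $t_2$, with $\dim U\leq s$, such that every $P_i$ with $i\in J$ is at negligible distance from $U$ in the norm $[\cdot]_{t_2}$.
\end{proposition}
\begin{proof}
On the Euclidean space of scalar operators of order and degree at most $t_1$, consider the linear maps
$$
\Phi(E)=EQ,\qquad\Psi(E)=\cL EQ,
$$
with the norm $[\cdot]_{t_2}$ on their ranges. The algorithm can compute both.

We claim that if $\|E\|\leq1$ and $\Psi(E)$ is negligible, then $\Phi(E)$ is at negligible distance from the span of $P_1,\ldots,P_s$. Write $EP_i=R_iP_i$, where $R_i(x)$ is a moderate real polynomial. By \eqref{decompEq},
$$
0\equiv\cL EQ\equiv\sum_i\omega_i'(\cL_iR_i)P_i .
$$
Lemma \ref{isoLem}(b) shows that each $\cL_iR_i$ is negligible. By Lemmas \ref{eqLem} and \ref{algLem}(c), each $\cD R_i$ is negligible. Since $R_i$ does not involve $\xi$, this says that $\nabla R_i$ is negligible. By \eqref{poinEq}, $R_i$ differs negligibly from a constant. As $EQ\equiv\sum\omega_i'R_iP_i$, the claim follows.

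Conversely, apply Lemma \ref{isoLem}(a) to the constants $\omega_1',\ldots,\omega_s'$. For each $i\leq s$ it gives a moderate operator $E_i$ with $E_iQ\equiv P_i$. Its order and degree depend only on $k$ and $r$, so they are at most $t_1$. By Lemma \ref{eqLem}, $\Psi(E_i)\equiv\cL P_i\equiv0$. Choose $c>0$ with $[\Psi(E_i)]_{t_2}\leq\eps^{2c}$ for all $i$.

The algorithm guesses a power of two $\tau\in[\eps,1]$, and we consider a guess with $\tau=\Theta(\eps^c)$, taking $c<1$. Let $W$ be the span of the right singular vectors of $\Psi$ with singular value at most $\tau$, including the kernel. The distance from $E_i$ to $W$ is at most $\eps^{2c}/\tau$, which is negligible. By the claim, the restriction of $\Phi$ to $W$ is at negligible distance, in operator norm, from a map of rank at most $s$. Let $U$ be the span of its top $s$ left singular vectors. Then $\Phi$ sends every moderate element of $W$ to within negligible distance of $U$. Since $\Phi$ has moderate norm, $P_i\equiv\Phi(E_i)$ is at negligible distance from $U$. The same holds for all components equivalent to $P_i$.
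\end{proof}

It remains to pass from moments to a potential.

\begin{proposition}\label{scoreProp}
If no component is flat, then for each $i\in J$ a bounded number of guesses yields a Gibbs distribution $\hat P$ of degree $r$ with $\dtv(\hat P,P_i)$ negligible.
\end{proposition}
\begin{proof}
The algorithm guesses a point $G$ of an $\eps$-net of the ball of radius $1/\eps$ in $U$, and a power of two $B\in[1,1/\eps]$. For the right guesses, $[G-P_i]_{t_2}$ is negligible, and $B$ is moderate and at least $2\|\nabla(p_i-p_0)\|_*$. It then solves the semidefinite program
$$
\text{minimize }\ [(\nabla+\nabla p)G]_r\quad\text{over admissible SoS-convex $p$ with }\|\nabla(p-p_0)\|_*\leq B .
$$
For each feasible $p$ the operator $\nabla+\nabla p=\nabla_0+\nabla(p-p_0)$ is moderate, so
$$
(\nabla+\nabla p)G\equiv(\nabla+\nabla p)P_i=\nabla(p-p_i)\,P_i .
$$
Since $p_i$ is feasible, the minimum is negligible. For the minimizer $p$, testing against $\nabla(p-p_i)$ shows that $\|\nabla(p-p_i)\|_i$ is negligible.

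We output the potential $\hat p=p+(\eps/d)|x|^2$. The added term makes $e^{-\hat p}$ integrable, and its gradient has norm $\lesssim\eps/\sqrt d$ under $P_i$. By \eqref{poinEq}, $\var_i(\hat p-p_i)$ is negligible, and Lemma \ref{tvLem} completes the proof.
\end{proof}

This is the only place where SoS-convexity is used. For general convex potentials, the same program without that constraint still gives a polynomial $\hat p$ with $\var_i(\hat p-p_i)$ negligible.

\section{Putting Everything Together}\label{allSec}

\begin{proof}[Proof of Proposition \ref{listProp}]
Starting from the whole input, the algorithm makes at most $k$ passes. In each pass it runs the filter, guesses a round, and guesses one of three actions:
\begin{enumerate}
\item Split along the polynomial $f$ of that round.
\item Compute $p_0$ and $\cL$, and split along one of the linear functions of Proposition \ref{flatProp}.
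\item Compute $p_0$ and $\cL$, and output a distribution as in Propositions \ref{spanProp} and \ref{scoreProp}.
\end{enumerate}
There are $\poly(d/\eps)$ sequences of guesses. In the rounds where we need actions 2 and 3, \eqref{sobEq} and Taylor's formula show that $\|\cdot\|_*$ is within a factor $\poly(d/\eps)$ of the norm of the coefficient vector. So our convex programs have polynomially bounded data and domains. We abandon any branch on which this fails or a program is infeasible.

In known coordinates, every output potential is $(\eps/d)$-strongly convex and has polynomially bounded coefficients. Hence we can sample from the distribution and compute its normalizing constant to any inverse polynomial accuracy in polynomial time \cite{lv1}.

Now take the sequence of counterexamples from Section \ref{neglSec}, and let $i$ be a component of non-negligible weight. Suppose that a pass begins with a set $Y$ representing some $J\ni i$. Choose the round given by Proposition \ref{filterProp}. If $f$ is splitting, take action 1. Otherwise take action 2 if there is a flat component, and action 3 if there is none. In the first two cases, Lemma \ref{splitLem} lets the next pass begin with a set representing a proper subset of $J$ that contains $i$. This can happen at most $k-1$ times. So we reach action 3 and output a distribution at negligible distance from $P_i$. This contradicts the choice of the counterexamples.
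\end{proof}

\begin{proof}[Proof of Theorem \ref{mainThm}]
Let $c$ be a sufficiently small constant. We may assume that $\kappa\leq\eps^{-c}$, since otherwise there is nothing to prove. In particular $\eps\leq2^{-1/c}$. Form all mixtures of $k$ members of the list whose weights are multiples of $1/\lceil1/\eps\rceil$. If the sample is good, one of them is within $O(\eps^{c_0})$ of $X$, because the components of weight less than $\eps^{c_0}$ can be ignored. The tournament of Section \ref{sampleSec} returns a mixture with error $O(\eps^{c_0})\leq\eps^c$.
\end{proof}

Corollary \ref{mainCor} follows from Proposition \ref{examplesProp}(a).

\section{Nearly Linear Error}\label{linSec}

Once we have rough estimates of the components, Lemma \ref{tvLem} places $X$ very close to a known linear space of densities. The next lemma shows that this space is well conditioned.

\begin{lemma}\label{indepLem}
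For every $D$ there is a constant $C_D\geq1$ with the following property. Let $P_1,\ldots,P_s$, with $s\leq k$, be $\kappa$-smooth Gibbs distributions of degree $r$ at pairwise total variation distance at least $1/\kappa$. Then all real polynomials $R_i$ of degree at most $D$ satisfy
$$
\max_i\|R_i\|_i\leq\kappa^{C_D}\Big|\sum_iR_iP_i\Big|_{L^1}.
$$
\end{lemma}
\begin{proof}
Otherwise take a counterexample with exponent $n$ for each $n$, normalized so that the maximum is $1$ and is attained at $i=1$. Use the conventions of Section \ref{neglSec} with $\eps=\kappa^{-n}$, and take $T$ large in terms of $D$. Let $J\ni1$ be a minimal set for which $G=\sum_{i\in J}R_iP_i$ has negligible $L^1$ norm. Let $Q=F$ be the uniform mixture of the components in $J$, in isotropic position.

There is no splitting polynomial. If there were, we could restrict $G$ to the side of the split in Lemma \ref{splitLem} that carries $P_1$, and Cauchy--Schwarz would give a smaller $J$. Inequalities \eqref{domEq} and \eqref{poinEq} are immediate for $Q=F$. It follows that $\rho$ is moderate and that every component is round. So \eqref{covEq}--\eqref{momEq} hold by the same proof as before, and the results of Section \ref{odeSec} apply. No two components are equivalent, since their distances are not negligible. Finally, for $g$ of degree at most $T$,
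$$
|G(g)|\leq|G|_{L^1}^{1/2}\Big(\sum_{i\in J}P_i(g^2|R_i|)\Big)^{1/2}\ll\|g\|_* .
$$
Lemma \ref{isoLem}(b) now says that $R_1$ is negligible, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linearThm}]
We may assume that $\gamma<1$, and we let constants depend on $\gamma$. With $c_0$ as in Proposition \ref{listProp}, define
$$
c_1=c_0,\qquad D_j=r\lceil1/c_j\rceil,\qquad c_{j+1}=\min(c_j,\gamma)/(4C_{D_j}).
$$
If $C$ is large, we may assume that $\eps$ is small and $\kappa\leq\eps^{-c_{k^2+1}}$, since otherwise the claimed bound exceeds $1$.

\emph{A linear model.} For some $j\leq k^2$, no distance between two components lies in $(\eps^{c_j},\eps^{c_{j+1}})$. Let $P_1,\ldots,P_s$ be a maximal set of components at pairwise distance more than $\eps^{c_j}$. These distances are then at least $\eps^{c_{j+1}}$. All weights are at least $\eps^{c_0}$, so the list contains distributions $\hat P_a$ with $\dtv(\hat P_a,P_a)\leq\eps^{c_0}$ for $a\leq s$. The algorithm guesses $j$ and these distributions. Put $D=D_j$ and
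$$
H=\sum_a\hat P_a,\qquad\pi_a=\hat P_a/H,\qquad V=\Big\{\sum_aR_a\pi_a:\ \deg R_a\leq D\Big\}.
$$

Fact \ref{cwFact} gives $\|R\|_{\hat P_a}=\Theta(\|R\|_a)$ for $\deg R\leq D$. By Cauchy--Schwarz, $|R(\hat P_a-P_a)|_{L^1}=O(\eps^{c_0/2}\|R\|_a)$. So Lemma \ref{indepLem}, with $\eps^{-c_{j+1}}$ in place of $\kappa$, implies that
\begin{equation}\label{condEq}
\sum_a\|R_a\|_{\hat P_a}=O(\eps^{-\gamma/4})\,|\psi H|_{L^1}\qquad\text{for all }\psi=\sum_aR_a\pi_a\in V.
\end{equation}

Every component is within $2\eps^{c_j}$ of some $\hat P_a$. By Lemma \ref{tvLem}, it is within $O(\eps)$ of $R\hat P_a$, where $\deg R\leq D$ and $\|R-1\|_{\hat P_a}=O(\eps^{c_j})$. Thus there is a $\phi\in V$ with $|X-\phi H|_{L^1}=O(\eps)$ and $H(\phi^2)=O(1)$. The moment bounds of Fact \ref{cwFact} show that the set $|R-1|>1/2$ contributes only $O(\eps)$ to $|R\hat P_a|_{L^1}$. So $X$ is within $O(\eps)$ of a measure bounded by $3H/2$, and the set $\{X>2H\}$ has $X$-probability $O(\eps)$.

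\emph{Robust estimation.} Let $m=\lceil1/\gamma\rceil$. By semidefinite programming, the algorithm finds a measure $Q$ of largest total mass that puts mass at most $1/N$ on each noisy sample and satisfies
\begin{equation}\label{sdpEq}
Q(\pi_af^2)\leq3\|f\|_{\hat P_a}^2\qquad\text{for all $a$ and all $f$ of degree at most $mD$.}
\end{equation}

To analyze it, let $K_a$ be the sum of the squares of a $\hat P_a$-orthonormal basis of these polynomials. Let $M=\hat P_a(K_a)/\eps=\poly(d/\eps)$, and let $A$ be the set where $X\leq2H$ and $\pi_aK_a\leq M$ for all $a$. By Markov's inequality, $X(A)=1-O(\eps)$. Let $X'$ be the restriction of $X$ to $A$, so that $\pi_aX'\leq2\hat P_a$. Let $Q'$ be the restriction to $A$ of the empirical distribution before corruption.

For $\|f\|_{\hat P_a}\leq1$, the functions $1_A$, $1_A\pi_af$ and $1_A\pi_af^2$ are bounded by $M$. As $f$ and the $\hat P_a$ vary, their level sets have VC dimension $\poly(d)$, as in Section \ref{sampleSec}. So with high probability $Q'$ and $X'$ agree on all of them to within $\eps$. Then $Q'$ satisfies \eqref{sdpEq}, and deleting its corrupted points gives a feasible measure of mass $1-O(\eps)$. It follows that $|Q-Q'|_{L^1}=O(\eps)$.

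For $\deg R\leq D$, H\"older's inequality and \eqref{sdpEq} with $f=R^m$ give
$$
|(Q-Q')(\pi_aR)|\leq O(\eps)^{1-1/(2m)}\big((Q+Q')(\pi_aR^{2m})\big)^{1/(2m)}=O(\eps^{1-\gamma/2})\|R\|_{\hat P_a}.
$$
The same bound holds for $X'-\phi H$ in place of $Q-Q'$, because
$$
H(|\phi|\pi_aR^{2m})\leq H(\phi^2)^{1/2}\|R^{2m}\|_{\hat P_a}=O(\|R\|_{\hat P_a}^{2m}).
$$
Combining these estimates with \eqref{condEq},
$$
|Q(\psi)-H(\phi\psi)|=O(\eps^{1-3\gamma/4})\,|\psi H|_{L^1}\qquad\text{for all }\psi\in V.
$$

\emph{The hypothesis.} The algorithm solves for the $\hat\phi\in V$ with $H(\hat\phi\psi)=Q(\psi)$ for all $\psi\in V$. Taking $\psi=\hat\phi-\phi$ gives
$$
|\psi H|_{L^1}^2\leq kH(\psi^2)=O(\eps^{1-3\gamma/4})\,|\psi H|_{L^1}.
$$
Hence $|\hat\phi H-X'|_{L^1}=O(\eps^{1-3\gamma/4})$. Truncating $\hat\phi$ to $[0,2]$ does not increase this distance, since $0\leq X'\leq2H$. After normalization we obtain a density that can be sampled by rejection from $H/s$. We discard any guess for which the truncated measure has mass less than $1/2$.

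All the integrals used here can be estimated to inverse polynomial accuracy by sampling from the $\hat P_a$. This accuracy suffices because \eqref{condEq} bounds the condition number of the linear system. A tournament over the guesses returns a hypothesis with error $O(\eps^{1-3\gamma/4})$.
\end{proof}

\section{Conclusions and Further Work}\label{concSec}

Robust learning of overlapping mixtures does not require formulas for the moments. Our algorithm uses only a differential equation for each component and a few dimension-free inequalities for polynomials. Three questions remain.

First, is every Gibbs distribution of degree $r$ in fact $O_r(1)$-smooth? We prove this for products of experts, but for general convex polynomials we only have the bound $\poly(d)$. A positive answer would remove $\kappa$ from Theorem \ref{mainThm}. Any proof must use the bound on the degree, since the first inequality of Lemma \ref{bernsteinLem} has no dimension-free analogue for the uniform distribution on a ball.

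Second, Theorem \ref{linearThm} is improper and needs a lower bound on the weights. The difficulty is that a component with weight between $\eps$ and $\eps^{c_0}$ is too large to ignore, but may be missed by Proposition \ref{listProp}.

Finally, our proof by contradiction gives no explicit value for $c$, and the degree $T$ grows quickly with $k$. It would be interesting to know whether the dependence on the dimension can be reduced to $d^{O(kr)}$.

\begin{thebibliography}{99}\small

\bibitem{aopt} A.~A. Ahmadi, A.~Olshevsky, P.~Parrilo and J.~Tsitsiklis. NP-hardness of deciding convexity of quartic polynomials and related problems. \emph{Math. Program.} 137, 2013.

\bibitem{bdjkkv} A.~Bakshi, I.~Diakonikolas, H.~Jia, D.~Kane, P.~Kothari and S.~Vempala. Robustly learning mixtures of $k$ arbitrary Gaussians. STOC 2022.

\bibitem{bk} A.~Bakshi and P.~Kothari. Outlier-robust clustering of non-spherical mixtures. arXiv:2005.02970.

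\bibitem{bkas} K.~Balasubramanian and S.~Kasiviswanathan. A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. arXiv:2610.07728.

\bibitem{bat} D.~Batenkov. Moment inversion problem for piecewise D-finite functions. arXiv:0901.4665.

\bibitem{bs} M.~Belkin and K.~Sinha. Polynomial learning of distribution families. FOCS 2010.

\bibitem{bkl} P.~Bizeul, B.~Klartag and J.~Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474.

\bibitem{be} S.~Bubeck and R.~Eldan. The entropic barrier: a simple and optimal universal self-concordant barrier. COLT 2015.

\bibitem{cw} A.~Carbery and J.~Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$. \emph{Math. Res. Lett.} 8, 2001.

\bibitem{cfm} D.~Cordero-Erausquin, M.~Fradelizi and B.~Maurey. The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems. \emph{J. Funct. Anal.} 214, 2004.

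\bibitem{dhkk} I.~Diakonikolas, S.~Hopkins, D.~Kane and S.~Karmalkar. Robustly learning any clusterable mixture of Gaussians. arXiv:2005.06417.

\bibitem{dkk} I.~Diakonikolas, G.~Kamath, D.~Kane, J.~Li, A.~Moitra and A.~Stewart. Robust estimators in high dimensions without the computational intractability. FOCS 2016.

\bibitem{dks} I.~Diakonikolas, D.~Kane and A.~Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. FOCS 2017.

\bibitem{hyv} A.~Hyv\"arinen. Estimation of non-normalized statistical models by score matching. \emph{J. Mach. Learn. Res.} 6, 2005.

\bibitem{kane} D.~Kane. Robust learning of mixtures of Gaussians. SODA 2021.

\bibitem{km} M.~Karpinski and A.~Macintyre. Polynomial bounds for VC dimension of sigmoidal and general Pfaffian neural networks. \emph{J. Comput. Syst. Sci.} 54, 1997.

\bibitem{ks} P.~Kothari, J.~Steinhardt and D.~Steurer. Robust moment estimation and improved clustering via sum of squares. STOC 2018.

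\bibitem{lrv} K.~Lai, A.~Rao and S.~Vempala. Agnostic estimation of mean and covariance. FOCS 2016.

\bibitem{lm1} A.~Liu and A.~Moitra. Settling the robust learnability of mixtures of Gaussians. STOC 2021.

\bibitem{lm2} A.~Liu and A.~Moitra. Learning GMMs with nearly optimal robustness guarantees. COLT 2022.

\bibitem{lv1} L.~Lov\'asz and S.~Vempala. Fast algorithms for logconcave functions: sampling, rounding, integration and optimization. FOCS 2006.

\bibitem{lv2} L.~Lov\'asz and S.~Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms} 30, 2007.

\bibitem{prslmr} C.~Pabbaraju, D.~Rohatgi, A.~Sevekari, H.~Lee, A.~Moitra and A.~Risteski. Provable benefits of score matching. NeurIPS 2023.

\bibitem{psbr} A.~Prasad, A.~Suggala, S.~Balakrishnan and P.~Ravikumar. Robust estimation via robust gradient estimation. \emph{J. R. Stat. Soc. B} 82, 2020.

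\bibitem{singer} M.~Singer. Testing reducibility of linear differential operators: a group theoretic perspective. \emph{Appl. Algebra Engrg. Comm. Comput.} 7, 1996.

\bibitem{sjmvl} D.~Smedira, A.~Jayakumar, S.~Misra, M.~Vuffray and A.~Lokhov. Finite sample bounds for learning with score matching. arXiv:2605.14168.

\bibitem{ss} M.~Sood and D.~Shah. Learning mixtures of exponential family. arXiv:2611.15698.

\bibitem{vms} R.~Vidal, Y.~Ma and S.~Sastry. Generalized principal component analysis (GPCA). \emph{IEEE Trans. Pattern Anal. Mach. Intell.} 27, 2005.

\end{thebibliography}

\end{document}
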